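# Inelastic collisions of excited solitons for the energy-critical wave equation in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** A pure multi-soliton of the focusing quintic wave equation in three dimensions behaves, as $t\to+\infty$, like a sum of travelling waves with distinct velocities. We allow the scales and centers to drift more slowly than any power of $t$. We prove that a multi-soliton with at least two solitons carries energy outside arbitrarily large light cones as $t\to-\infty$, so that the collision is inelastic. The number of solitons and their velocities are arbitrary, and the profiles may change sign. No rate of convergence is needed if all the profiles but one are nondegenerate. For fixed parameters we also treat arbitrary profiles, under an explicit rate which is void if one of them is not $O(|x|^{-3})$. The radiation is detected in the interaction of the tails, by a monodromy argument.

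## 1. Introduction and main results

### 1.1. Soliton resolution, non-radiative solutions, and collisions

We consider, without any symmetry, the equation
$$\Box u:=\partial_t^2u-\Delta u=u^5,\qquad \vec u=(u,\partial_tu)\in\mathcal H=(\dot H^1\times L^2)(\mathbb R^3).\tag{1.1}$$
Let $\Sigma$ be the set of nonzero solutions $Q\in\dot H^1$ of $-\Delta Q=Q^5$. For $|\ell|<1$, set $Q_\ell(x)=Q((I-\ell\otimes\ell)^{-1/2}x)$ and $\vec Q_\ell=(Q_\ell,-\ell\cdot\nabla Q_\ell)$. Then $Q_\ell(x-\ell t)$ solves (1.1), and is called a soliton or a travelling wave. Besides the ground state, $\Sigma$ contains infinitely many sign-changing *excited states* [Di], which are not classified.

Bounded solutions decompose into solitons and radiation along a sequence of times [DJKM]. In the radial case the decomposition holds for all times, in every dimension [DKM1, DKM3, DKMM, CDKM2, JL]. These radial proofs are tied to the fact that solitons cannot collide without radiating. This motivated the classification of radial non-radiative solutions by their behaviour at infinity in [CDKM1]. Small nonradial non-radiative solutions outside a cone are described in [CL].

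Much less is known about collisions of moving solitons. Martel and Merle [MM1] proved inelasticity for a two-soliton made of ground states in dimension five, apart from one exceptional choice of parameters. They later treated more general parameters [MM2], and multi-solitons with collinear speeds which converge faster than $t^{-1/2-\delta}$ [MM3]. Multi-solitons were constructed in dimension three in [Ka], and from excited states in dimensions four and five in [Yu1, Yu2]. We know of no published inelasticity result for moving solitons in dimension three, nor for excited states in any dimension.

The method of [MM1] computes the response of each soliton to the tail of the others. For a general $Q\in\Sigma$ this response is unknown, and may vanish to high order. We use instead a part of the radiation which depends on the tails alone.

### 1.2. Inelasticity of multi-solitons

We write $(f,g)_{\lambda}=(\lambda^{-1/2}f(\cdot/\lambda),\lambda^{-3/2}g(\cdot/\lambda))$.

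**Definition 1.1.** A solution $u$ of (1.1) on $[T,\infty)$ is a *pure $J$-soliton* if there exist distinct velocities $\ell_1,\dots,\ell_J$, compact sets $\mathcal K_j\subset\Sigma$, and continuous functions $Q_j(t)\in\mathcal K_j$, $\lambda_j(t)>0$, $x_j(t)\in\mathbb R^3$ such that
$$d(t):=\Big\|\vec u(t)-\sum_{j}\big(\vec Q_j(t)_{\ell_j}\big)_{\lambda_j(t)}(\cdot-x_j(t))\Big\|_{\mathcal H}\longrightarrow0\quad\text{as }t\to+\infty,\tag{1.2}$$
$$\lambda_j(t)+\lambda_j(t)^{-1}+|x_j(t)-\ell_jt|=O(t^\varepsilon)\quad\text{for all }\varepsilon>0.\tag{1.3}$$
It is *unmodulated* if $\mathcal K_j=\{Q_j\}$, $\lambda_j=1$ and $x_j=\ell_jt$. Constant scales and translations are then absorbed in $Q_j$.

By the small data theory and finite speed of propagation, $u$ extends to $\{t+|x|>A_0\}$ for some large $A_0$, and the following limit exists for $A\ge A_0$:
$$E_-(A)=\lim_{t\to-\infty}\int_{|x|>A+|t|}|\nabla_{t,x}u(t,x)|^2\,dx .$$

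As in [DKM2], $Q\in\Sigma$ is *nondegenerate* if the kernel of $L_Q=-\Delta-5Q^4$ in $\dot H^1$ is the tangent space to the conformal orbit of $Q$. This holds for the ground state and for the excited states studied in [MW, CHS]. We know of no degenerate example.

The Kelvin transform of $Q$ belongs to $\Sigma$, hence is analytic. Therefore $Q=|x|^{1-2\kappa}Y(x)+O(|x|^{-\kappa-1})$, for an integer $\kappa=\kappa(Q)\ge1$ and a harmonic polynomial $Y\neq0$ of degree $\kappa-1$. Harmonic polynomials are always understood to be homogeneous.

**Theorem 1.2 (Collisions are inelastic).** *Let $u$ be a pure $J$-soliton with $J\ge2$. Assume one of the following.*

*(a) For every $j$, with at most one exception, the elements of $\mathcal K_j$ are nondegenerate.*

*(b) $u$ is unmodulated and $\kappa:=\min_j\kappa(Q_j)\le2$.*

*(c) $u$ is unmodulated and $d(t)=O(t^{-\alpha})$ for some $\alpha>\kappa-2$.*

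*Then $E_-(A)>0$ for every $A\ge A_0$.*

In particular $u$ is not a radiation-free sum of solitons as $t\to-\infty$, whatever their number, profiles and scales.

Theorem 1.2 follows from a result which has no assumption on the profiles. Write $X=(t,x)$ and $X\cdot X=t^2-|x|^2$, and let $e_j=(1-|\ell_j|^2)^{-1/2}(1,\ell_j)$. We decompose $X=\tau_je_j+y_j$ with $y_j$ in the Euclidean space $e_j^\perp$. We set $r_j=|y_j|$, so that $r_j^2=\tau_j^2-X\cdot X$, and call $\mathbb R_+e_j$ the $j$-th *ray*.

Given $k\ge1$ and real harmonic polynomials $Y_{jl}$ of degree $l$ on $e_j^\perp$, let
$$f_j^\pm=\sum_{l=0}^{k-1}Y_{jl}(\partial_{y_j})\frac{(\tau_j\pm r_j)^{l+1-k}}{r_j},\qquad f_j=\frac{f_j^++f_j^-}2 .\tag{1.4}$$
If $\sum_jf_j^+=\sum_jf_j^-$, we call $v=\sum_jf_j$ a *multipole field of order $k$*, with *components* $f_j$. A component is *simple* if $Y_{jl}=0$ for $1\le l\le k-2$. This is automatic when $k\le2$.

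**Theorem 1.3 (Non-radiative multi-solitons).** *Let $u$ be a pure $J$-soliton, $J\ge1$, with $E_-(A)=0$ for some $A$. Then one of the following holds.*

*(i) $J=1$ and $u$ is a travelling wave.*

*(ii) For some $k\ge3$, $\lambda^ku(\lambda X)$ converges as $\lambda\to\infty$, on $\{t+|x|>0\}$ minus the rays, to a multipole field of order $k$. This field has at least two nonzero components, and no nonzero component is simple.*

**Comments.**

*Exceptional parameters.* Theorem 1.2 has no non-cancellation condition on the signs, sizes or velocities, and $u$ need not be global. We do not obtain a quantitative lower bound on $E_-(A)$.

*What remains open.* We do not exclude (ii) in general. By the proof of Theorem 1.2, it requires at least two degenerate solitons. We also do not treat equal velocities, or scales and drifts which are powers of $t$.

**Strategy and novelties.** Suppose that $E_-(A)=0$. In Sections 2 and 3 we show that the leading term of $u$ at infinity is a multipole field $v$, with no information on the dynamics inside the solitons. The source $v^5$ radiates, and this radiation must be cancelled by sources located on the rays. It follows that a Radon transform of $v^5$ is an elementary function.

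The main novelty is the proof that this is impossible. If $v$ has several components, we continue the transform to complex null directions, where it produces periods of elliptic curves. Their monodromy isolates a single pair of solitons (Section 4). If $v$ has one component, the same obstruction applies to $\partial_{e_1}u$. It gives a recurrence for Legendre functions, which we exclude by locating its poles (Section 5). Unique continuation from infinity then shows that $\partial_{e_1}u=0$ (Section 6).

Several tools are classical. The description of radiation by the Radon transform goes back to Friedlander [Fr]. Pinched integrals and their monodromy are treated in [Ph]. Looking at the extreme pole of a solution of a recurrence is an idea of Abramov [Ab]. Our Carleman estimate is a simple form of those of Alexakis and Shao [AS].

## 2. Notation and preliminaries

### 2.1. Notation

From now on $u$ is a pure $J$-soliton with $E_-(A)=0$. We may take $A$ as large as we wish. Set
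$$R=t+|x|,\quad\Omega=\{R>A\},\quad r=1+\min_jr_j,\quad\rho=\min(r,R),\quad m_b=r^{-1}\rho^{1-b}.$$
Let $|X|$ be the Euclidean norm. In $\Omega$ we have $R\approx|X|$ and $\rho\approx r$ if $t\ge0$, while $r\approx|X|$ and $\rho\approx R$ if $t\le0$.

We write $f\lesssim_*g$, or $f=O_*(g)$, if $|f|\le C_\varepsilon|X|^\varepsilon g$ for every $\varepsilon>0$. An exponent $a+$ stands for any exponent larger than $a$. For a null vector $n$ we set $\omega_j=n\cdot e_j$.

Define
$$G_\pm H(t,x)=\frac1{4\pi}\int_{\mathbb R^3}H(t\pm|z|,x+z)\frac{dz}{|z|}.$$
These operators are Lorentz invariant and adjoint to each other. On functions of $y_j$ they reduce to the Newton potential. The projection $y_j$ is bi-Lipschitz on each half of a light cone, and $|Y|\lesssim|X|+r_j(Y)$ on the cone with vertex $X$. Hence, for $a>0$, $a\ne1$ and small $\varepsilon\ge0$,
$$G_\pm(|X|^\varepsilon r^{-2-a})\lesssim|X|^\varepsilon r^{-\min(a,1)}.\tag{2.1}$$

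The following facts on (1.4) come from the identity $Y(\partial)g(r)=Y(y)(r^{-1}\partial_r)^lg$.

* The difference $f_j^+-f_j^-$ is rational. It vanishes only if $Y_{jl}=0$ for all $l<k-1$. A multipole field with a single component is thus independent of $\tau_j$.
* Let $L$ be the largest $l$ with $Y_{jl}\neq0$. Then $f_j=a_j/r_j^{2L+1}$, where $a_j$ is rational with poles only on $\{X\cdot X=0\}$, and
$$a_j=c\,\tau_j^{L+1-k}Y_{jL}(y_j)\quad\text{on the complex cone }\{r_j^2=0\},\qquad c\ne0.\tag{2.2}$$
* A multipole field is analytic across the light cone, since $\sum f_j^+$ is so on its future half and $\sum f_j^-$ on its past half. It satisfies $|\partial^\alpha v|\lesssim r^{-k-|\alpha|}$ on $\Omega\cap\{r\ge2\}$.

### 2.2. Pointwise bounds and representation formulas

**Proposition 2.1.** *The solution $u$ is smooth in $\Omega$, where $u=G_+(u^5)$ and $\partial^\alpha u\lesssim_*1/r$ for all $\alpha$. If $u$ is unmodulated, then $|u|\lesssim1/r$.*

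The proof is in Appendix A. The absence of radiation in the past enters through the next lemma.

**Lemma 2.2.** *One has $u=G_-(u^5)$ for $t-|x|>A$. Moreover, if $n=(1,\theta)$ with $\theta\in\mathbb S^2$, and $\chi\in C_c^\infty((A,\infty))$ has mean zero, then*
$$\int\partial^\alpha(u^5)\,\chi(n\cdot X)\,dX=0\quad\text{for all }\alpha.\tag{2.3}$$

*Proof.* Let $\varphi\in C_c^\infty(\{t-|x|>A\})$ and $\psi=G_+\varphi$. Then $\psi$ has bounded energy and is supported in $\Omega$. Integrating by parts gives $\int\varphi\,\partial_\mu u=-\int u^5\partial_\mu\psi$. Indeed the boundary term is bilinear in $\nabla_{t,x}u$ and $\nabla_{t,x}\psi$, so it tends to $0$ as $t\to-\infty$. Thus $u-G_-(u^5)$ is constant, and it is zero because it decays.

For (2.3), write $\chi=\chi_1'$ with $\chi_1$ compactly supported, and let $\psi=\int\chi_1(t-\theta\cdot x)g(\theta)\,d\theta$ with $g$ smooth. This is a free wave of finite energy, supported in $\Omega\cap\{|x|\ge t-C\}$. Its energy pairing with $u$ tends to $0$ as $t\to\pm\infty$, so $\int u^5\partial_t\psi=0$. Since $g$ is arbitrary, (2.3) holds for $\alpha=0$. The other cases follow by integration by parts. ∎

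### 2.3. Gain of regularity away from the solitons

**Proposition 2.3.** *For all $\alpha$, $\partial^\alpha u\lesssim_*\rho^{-|\alpha|}$.*

*Proof.* Extend $u$ to $\mathbb R^4$ by cutting it off near $\partial\Omega$. Let $P_\lambda$ be the space-time Littlewood–Paley projections, and $u_\lambda=P_\lambda u$. Fix $0<\delta<1/10$ and set
$$U_K=\{(X,\lambda):\ \lambda r\ge KR^\delta,\ \lambda\ge KR^{3\delta-1}\}.$$
We claim that for each $b\ge0$ there exists $K$ such that
$$|u_\lambda(X)|\lesssim R^{-b}\quad\text{on }U_K.\tag{2.4}$$
For large $R$, the set $U_K$ contains all frequencies $\lambda\ge R^{4\delta}/\rho$. For $\lambda\ge R^{\delta/2}$, Proposition 2.1 gives $u_\lambda=O(\lambda^{-\infty})$. Since $\delta$ is arbitrary, (2.4) implies the proposition, and we may assume $\lambda\le R^{\delta/2}$.

The case $b=0$ follows from Proposition 2.1. We assume (2.4) and prove it for $b+\delta/2$. We call *negligible* a term which is $O(R^{-\infty})$.

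**Step 1.** *Removing the solitons.* We have $P_\lambda(u^5)=P_\lambda\big(u^5-(P_{\le\lambda/100}u)^5\big)$, and the kernel of $P_\lambda$ decays rapidly at scale $1/\lambda$. Hence, for $K'\gg K$,
$$|\nabla u_\lambda|\lesssim\lambda R^{-b},\qquad P_\lambda(u^5)\lesssim_*r^{-4}R^{-b}\qquad\text{on }U_{K'}.$$
Let $\zeta_j$ be a cut-off to the tube around the $j$-th ray of radius $a=CK'\tau_j^\delta/\lambda$, and let $H_j=[\Box,\zeta_j]u_\lambda$. Take $(X,\lambda)\in U_{K''}$ with $K''\gg CK'$. Near $X$, up to a negligible term,
$$u_\lambda=G_\pm\Big(\big(1-\textstyle\sum_j\zeta_j\big)P_\lambda(u^5)-\sum_jH_j\Big).\tag{2.5}$$
The sign $+$ is always allowed. By Lemma 2.2, the sign $-$ is allowed when $r\le cR$ with $c$ small. In both cases $R(Y)\gtrsim R(X)$ on the cone of integration.

**Step 2.** *The small terms.* The first source in (2.5) is supported in $r\gtrsim R^{\delta/2}$, so it contributes $O(R^{(-b-\delta)+})$. If $r_j(X)\gtrsim R$, then $H_j$ contributes at most
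$$\frac{a^3}{R}\cdot\frac\lambda aR^{-b}\lesssim\frac{R^{2\delta}}{\lambda R}R^{-b}\lesssim R^{-b-\delta}.$$
This settles the case $r\ge cR$.

**Step 3.** *The nearest tube.* Assume $r_j(X)\le cR$, and write $X=(\tau,y)$ in the rest frame of $e_j$. Only the part $\tau_j\approx R$ of the tube matters. For $Y$ in this part, the spatial direction of $Y-X$ is close to $-\hat y=-y/|y|$. At such points, the kernel of $G_\pm$ has its wave front set close to the line $\mathbb R(1,\pm\hat y)$.

These two lines are distinct. We can thus choose $b_\pm\in C_c^\infty(\mathbb R^4\setminus0)$, vanishing near the corresponding line, such that $b_++b_-=1$ on the Littlewood–Paley annulus. By homogeneity, the kernel of $b_\pm(D/\lambda)G_\pm$ is $O(\lambda^2(\lambda|X-Y|)^{-\infty})$ at these points. Since $\lambda|X-Y|\gtrsim R^\delta$, the term $b_\pm(D/\lambda)G_\pm H_j(X)$ is negligible.

Finally, write $u_\lambda=\sum_\pm b_\pm(D/\lambda)u_\lambda$ and localise to $B(X,r/10)$, which costs a negligible term. Using (2.5) with the matching sign, and Step 2, we get the claim. ∎

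A *test function at $X$* is a function $\rho^{-4}\varphi_0((\cdot-X)/\rho)$, where $\rho=\rho(X)$ and $\varphi_0$ is supported in a small fixed ball. Estimates against test functions may depend on finitely many derivatives of $\varphi_0$.

**Corollary 2.4.** *Let $z$ be $u$ or a derivative of $u$, possibly minus a multipole field, and let $r(X)\ge2$. If $\int z\varphi\lesssim_*m_b(X)$ for the test functions at $X$, then $\partial^\alpha z(X)\lesssim_*\rho^{-|\alpha|}m_b(X)$.*

*Proof.* Mollify at scale $\rho R^{-\delta}$, with a kernel having many vanishing moments. The mollified function satisfies the bound with a loss $R^{C\delta}$. By Propositions 2.1 and 2.3, the error is $O_*(\min(R^{-N},1/r))$ with $N$ as large as we wish. It is therefore $O_*(R^{-N'}/r)$ with $N'$ as large as we wish. ∎

## 3. The far field of a non-radiative multi-soliton

In this section $w$ is either $u$ or $\partial_eu$ for a constant vector $e$. Thus $H=\Box w$ is a constant multiple of $u^4w$.

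**Proposition 3.1.** *Let $b\ge1$ be an integer. If $w\lesssim_*m_b$, there exists a multipole field $v$ of order $b$ such that $w-v\lesssim_*m_{b+1}$ for $r\ge2$.*

We know that $w\lesssim_*m_1$. By iteration, there are two possibilities. Either $w$ is *flat*, meaning that $w\lesssim_*m_b$ for all $b$. Or $w$ has a nonzero *leading field* $v$ of some order $k$, with $w\lesssim_*m_k$ and $w-v\lesssim_*m_{k+1}$.

### 3.1. Moments along the rays

We write $g=O_w(\tau^a)$ if, for some $N$,
$$\Big|\int g(s\tau)\chi(\tau)\,d\tau\Big|\lesssim s^a\|\chi\|_{C^N}$$
for all $\chi\in C_c^\infty((1/2,2))$ and all large $s$.

Fix cut-offs $\chi_j=\chi(r_j/\tau_j)$ to disjoint conic neighbourhoods of the rays, and an integer $L$. Let $T_j\psi$ be $\chi_j$ times the Taylor polynomial of $\psi$ in $y_j$ of degree less than $L$.

Suppose that $\Box\psi=0$ near the $j$-th ray and that $T_j\psi$ has compact support in $\Omega$. Replacing $\Delta_y$ by $\partial_\tau^2$ and integrating by parts, we find
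$$\int H\,T_j\psi=\sum_{l<L}\int\big(M_{jl}(\tau)(\partial_y)\psi\big)(\tau e_j)\,d\tau .\tag{3.1}$$
Here $M_{jl}(\tau)$ is a harmonic polynomial of degree $l$. Its coefficients are fixed linear combinations of the functions
$$\partial_\tau^{2i}\mu_{j\alpha},\qquad\mu_{j\alpha}(\tau)=\int(\chi_jH)(\tau e_j+y)\,y^\alpha dy,\qquad|\alpha|=l+2i<L.\tag{3.2}$$
For $\psi=\chi(n\cdot X)$, the sum over $j$ of (3.1) equals $\int h(s,n)\chi(s)\,ds$, where
$$h(s,n)=\sum_{j,l}\omega_j^{-l-1}N_{jl}(s/\omega_j)\big(y_j(n)\big),\qquad N_{jl}=\partial_\tau^lM_{jl}.\tag{3.3}$$

We shall use the following remainder estimate. Let $\psi$ be supported in an $O(s)$-neighbourhood of a null hyperplane or of a light cone. Assume that this support lies in $\{R\gtrsim s\}$, that it meets the rays only at $\tau_j\approx s$, and that $|\partial^\alpha\psi|\lesssim s^{-|\alpha|}$. Then $|\psi-\sum T_j\psi|\lesssim\min(1,r/s)^L$. Integrating in the coordinates $y_j$ gives
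$$F\lesssim_*r^{-4}m_b\quad\Longrightarrow\quad\Big|\int F\big(\psi-\textstyle\sum_jT_j\psi\big)\Big|\lesssim s^{(1-\min(L,b+1))+}.\tag{3.4}$$

**Lemma 3.2.** *Let $z\in\mathbb C$. Call $l$ regular if $-z-l-1$ is a nonnegative integer. Suppose that the finite sums $N_{jl}=\sum_i\tau^z(\log\tau)^iY^i_{jl}$ give $h=s^zg(n)$ in (3.3). Then $Y_{jl}^i=0$ for $i\ge2$, and $Y^1_{jl}=0$ unless $l$ is regular. If $g=0$, then $Y^1_{jl}=0$ for all $l$, and $Y_{jl}^0=0$ unless $l$ is regular.*

*Proof.* Consider a relation
$$\sum_{j,l}\omega_j^{-z-l-1}(Y_{jl}+Y'_{jl}\log\omega_j)(y_j(n))=0,$$
where $Y'_{jl}=0$ unless $l$ is regular. Continue it to complex null directions, near a generic point of $\{\omega_j=0\}$. Only the terms of index $j$ can be singular there.

If $z\notin\mathbb Z$, monodromy and the orthogonality of spherical harmonics give $Y_{jl}=0$. If $z\in\mathbb Z$, they give $Y'_{jl}=0$. A nonzero harmonic polynomial does not vanish on all complex null vectors. Considering the highest pole, we then get $Y_{jl}=0$ for every non-regular $l$.

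The lemma follows by applying this to the coefficients of the two highest powers of $\log s$. ∎

**Lemma 3.3.** *Assume that $p(s\partial_s)h=O_w(s^a)$, uniformly in $n=(1,\theta)$, for some polynomial $p\ne0$. Then each $N_{jl}$ is a finite sum of terms $\tau^z(\log\tau)^iY$, plus $O_w(\tau^{a+})$.*

*Proof.* All the $\theta$-derivatives of $h$ are $O_w(s^C)$, with the same $C$. By interpolation, those of $p(s\partial_s)h$ are $O_w(s^{a+})$.

Let $N_\nu$ be the coordinates of the $N_{jl}$ in bases $Y_\nu$, seen as functions of $\sigma=\log\tau$. Fix $\theta_0$. Then
$$\partial_\theta^\beta h(e^\sigma,\theta_0)=\sum_\nu p_{\beta\nu}(\partial_\sigma)\big[N_\nu(\sigma-\log\omega_j(\theta_0))\big],$$
where the polynomials $p_{\beta\nu}$ are defined by $\partial_\theta^\beta(\omega_j^{-z-l-1}Y_\nu)=p_{\beta\nu}(z)\omega_j^{-z}$ at $\theta_0$.

For $z\notin\mathbb Z$ these analytic functions of $\theta$ are linearly independent, by Lemma 3.2. Some maximal minor $P(z)$ of $(p_{\beta\nu})$ is therefore a nonzero polynomial. Cramer's rule gives $(Pp)(\partial_\sigma)N_\nu=O_w(\tau^{a+})$. Solving this equation with constant coefficients ends the proof. ∎

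### 3.2. Proof of Proposition 3.1

We take $L=b$. We have $H\lesssim_*r^{-4}m_b$, hence $M_{jl}=O_w(\tau^{0+})$.

**Step 1.** *Expansion of the moments.* By (2.3) and (3.4), $s\partial_sh=O_w(s^{-b+})$. We apply Lemma 3.3, and then Lemma 3.2 to each exponent with $\operatorname{Re}z>-b$. There $g=0$ unless $z=0$. So there are no logarithms, and the possible exponents in $N_{jl}$ are $0$ and the integers $z\le-l-1$.

We now integrate $l$ times. The bound on $M_{jl}$ excludes positive powers of $\tau$, and we obtain
$$M_{jl}=\sum_{k=l+1}^b\tau^{l+1-k}Y_{jlk}+O_w(\tau^{(l-b)+}).\tag{3.5}$$

**Step 2.** *The region $r\ge cR$, for any $c>0$.* Let $\varphi$ be a test function at $X$ and $\psi=G_-\varphi$. Then $\int w\varphi=\int H\psi$, and
$$|\partial^\alpha\psi(Y)|\lesssim R^{-1-|\alpha|}(R+|Y-X|)^{-1}.$$
If $|X|\gg R$, the region $|Y-X|\le|X|/2$ contributes $O_*(|X|^{-3}R^{1-b})$. Elsewhere the last factor is $O(1/|X|)$, and we use (3.4), (3.1) and (3.5).

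The potentials $G_\pm$ of the source $\tau^aY(\partial_y)\delta(y)$ are $Y(\partial_y)[(\tau\pm|y|)^a/4\pi|y|]$. Hence
$$\int\Big(w-\sum_{k\le b}v_k^+\Big)\varphi\lesssim_*m_{b+1},$$
where $v_k^\pm=\sum_jf_j^\pm$ is given by (1.4) with the polynomials $(-1)^lY_{jlk}/4\pi$.

By Lemma 2.2, the same holds with $v_k^-$ inside the future cone. Comparing homogeneities, we get $v_k^+=v_k^-$, and $v_k^+=0$ for $k<b$. By (2.2), this implies $Y_{jlk}=0$ for $k<b$. Set $v=v_b^+$ and $z=w-v$. Corollary 2.4 gives $\partial^\alpha z\lesssim_*R^{-|\alpha|}m_{b+1}$ in this region.

**Step 3.** *The region $2\le r\le cR$.* Work in the rest frame $(\tau,y)$ of the nearest ray. Let $\varphi$ be a test function at $X$, and $r=r(X)$. We subtract from $G_-\varphi$ a free wave having the same jet on the axis.

Let $Y$ run over an orthonormal basis of harmonic polynomials of degrees $l<b$, and set
$$\Phi=G_-\varphi-\sum_YY(\partial_y)\frac{a_Y(\tau+|y|)-a_Y(\tau-|y|)}{|y|},\qquad a_Y^{(2l+1)}=c_l\,\big(Y(\partial_y)G_-\varphi\big)(\cdot,0),$$
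with $a_Y=0$ in the past. For suitable constants $c_l$, all the derivatives of $\Phi$ of order less than $b$ vanish on the axis. Moreover $\Box\Phi=\varphi$.

The function $a_Y^{(2l+1)}$ is $O(r^{-2-l})$ and is supported in an interval of length $O(r)$. After this interval $a_Y$ is a polynomial of degree at most $2l$, which gives no contribution to $\Phi$. Thus $\Phi$ is supported in $\{|\tau-\tau(X)|\le|y|+Cr\}$, and
$$|\Phi|\lesssim r^{-2}(|y|/r)^b\ \text{ for }|y|\le r,\qquad|\Phi|\lesssim r^{-b}|y|^{b-2}\ \text{ for }|y|\ge r.$$

Let $\zeta$ be a cut-off to $|y|\le c'R$, where $c\ll c'\ll1$. The distribution $\Box v$ annihilates $\zeta\Phi$. Therefore, by Step 2,
$$\int z\varphi=\int\zeta\Phi H+\int\Phi\,[\Box,\zeta]z\lesssim_*r^{-b-1}+r^{-b}R^{-1}.$$
Corollary 2.4 ends the proof. ∎

### 3.3. The obstruction

Let $v,v'$ be multipole fields of orders $k,k'$, and let $q=4k+k'$. Take $L=q$. For future null vectors $n$, define
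$$\mathcal G[v^4v'](n)=\int_{\mathbb S^3}v^4v'\,\Big((n\cdot X)_+^{q-4}-\sum_jT_j(n\cdot X)^{q-4}\Big)\,dX .$$
The integrand is homogeneous of degree $-4$, so this does not depend on the Lorentz frame. We call $\mathcal G$ *elementary* if it is a finite sum
$$\sum_{j,l}\omega_j^{q-4-l}\,(Y_{jl}+Y'_{jl}\log\omega_j)(y_j(n)),\qquad Y'_{jl}=0\ \text{ for }l>q-4,\tag{3.6}$$
where $Y_{jl}$ and $Y'_{jl}$ are harmonic of degree $l$.

**Proposition 3.4.** *If $u$ and $w$ have leading fields $v$ and $v'$, then $\mathcal G[v^4v']$ is elementary.*

*Proof.* Write $H=cu^4w$. For $r\ge2$ we have $H-cv^4v'\lesssim_*r^{-4}m_{q-3}$. Apply (2.3) and (3.4) to $\psi=\chi(n\cdot X/s)$. The region $r\le2$ contributes only $O(s^{(1-q)+})$. Computing the contribution of $v^4v'$ in polar coordinates, we get
$$s\partial_s\big(h+c\,s^{3-q}\mathcal G\big)=O_w(s^{(2-q)+}).$$
Lemma 3.3 thus applies with $p(z)=z(z+q-3)$. The terms with exponent $z=3-q$ must give exactly $-cs^{3-q}\mathcal G$, and Lemma 3.2 yields (3.6). ∎

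## 4. Far fields with several velocities

**Proposition 4.1.** *Let $v$ be a multipole field with at least two nonzero components, one of which is simple. Then $\mathcal G[v^5]$ is not elementary.*

We discard the zero components, and assume that $f_2$ is simple. This assumption is only used in the next lemma.

### 4.1. An elliptic period

**Lemma 4.2.** *Let $e_1\ne e_2$. For all but finitely many complex null directions $\nu\perp e_1$, the form $f_2(e_1+s\nu)\,s^{-3/2}ds$ has a nonzero period on the elliptic curve $\mathsf y^2=s\,r_2^2(e_1+s\nu)$.*

*Proof.* Normalise $e_2\cdot\nu=1$, and let $\gamma=e_1\cdot e_2>1$. On the line $e_1+s\nu$ we have $\tau_2=\gamma+s$ and $r_2^2=\tau_2^2-1$, so the curve does not depend on $\nu$. The forms below are odd in $\mathsf y$ and have poles only at branch points. They therefore have no residues. Write $[g]$ for the cohomology class of $g(e_1+s\nu)s^{-3/2}ds$.

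If $g$ is homogeneous of degree $-a$, then $\partial_{e_1}g=-ag-s\partial_sg$ on the line. Hence
$$[\partial_{e_1}g]=-(a+\tfrac12)[g].$$
Let $y_\pm$ be conjugate complex coordinates on the plane orthogonal to $e_1$ and $e_2$. On the line $y_\pm=s\nu_\pm$, and $\nu_+\nu_-$ is a nonzero constant. The term $l=k-1$ of $f_2$ is a linear combination of the functions $\partial_{e_1}^{k-1-m}(y_\pm^mr_2^{-2m-1})$, $0\le m\le k-1$.

Put $\tau_2=\cosh\eta$ and $I_n=[\cosh(n\eta)/r_2]$. Since $f_2$ is simple,
$$[f_2]=\sum_{m\ge1,\pm}c_{m\pm}\nu_\pm^m\,[s^mr_2^{-2m-1}]+c_0I_0+c_0'I_{k-1},$$
with coefficients which are not all zero, and $c_0'=0$ if $k=1$. It suffices to show that this Laurent polynomial in $\nu_+$ is nonzero.

For $m\ge1$, the class $[s^mr_2^{-2m-1}]$ has a nonzero period on the cycle above $[0,\infty]$, because the integrand is positive and integrable there.

Next, $I_1-\gamma I_0$ is the class of a nonzero holomorphic form, while $I_0$ is represented by a form with a single double pole. An elliptic function cannot have a single simple pole, so $I_0$ and $I_1$ are independent. Differentiating $s^{-1/2}\sinh n\eta$ gives
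$$(2n-1)I_{n+1}=4n\gamma I_n-(2n+1)I_{n-1}.$$
Since $\gamma>1$, the coefficient of $I_1$ in $I_n$ increases strictly with $n$. So $I_0$ and $I_{k-1}$ are independent for $k\ge2$. ∎

### 4.2. Proof of Proposition 4.1

We argue by contradiction. Here $q=5k$.

**Step 1.** *Choice of a frame.* Choose a unit timelike vector $e_0$ near $e_2$ such that $\max_je_0\cdot e_j$ is attained at a single index. This index is not $2$, and we call it $1$. Take $e_0$ as time axis, and choose the first axis so that $\ell_1=(\beta,0,0)$. Then $\beta>|\ell_j|$ for $j\neq1$. We shall use the complex null vectors
$$n(z)=(1,\cos\phi,\sin\phi,0),\qquad z=e^{i\phi}.$$
The third axis is any unit vector orthogonal to $e_0$ and $e_1$. As $e_0$ moves, it covers an open subset of the unit sphere of $e_1^\perp$. We can thus make the conic $n(z)$ avoid any given finite set of null directions.

Let $z_0$ correspond to $\phi=i\vartheta_0$, where $\beta\cosh\vartheta_0=1$ and $\vartheta_0>0$. This is a simple zero of $\omega_1$. Let $\nu=n(z_0)$, let $z_2$ be a zero of $\omega_2$, and set $\gamma_j=e_1\cdot e_j$. We arrange that:

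* $\nu$ satisfies the conclusion of Lemma 4.2, and the numbers $(-\gamma_j\pm1)/(e_j\cdot\nu)$, $j\ne1$, are finite and distinct;
* at $z_2$, one has $\omega_1\ne0$, and $\omega_j(\omega_j^2-2\gamma_j\omega_1\omega_j+\omega_1^2)\neq0$ for $j\neq1,2$.

The first condition excludes finitely many directions because the vectors $y_1(e_j)/(\gamma_j\mp1)$ are distinct. So does the second, because the last factor is a product of two linear forms given by null vectors, which are not proportional to $e_2$.

**Step 2.** *Reduction to an integral over a plane.* Parametrise the null directions by
$$n=(1+\zeta\bar\zeta,\ \zeta+\bar\zeta,\ -i(\zeta-\bar\zeta),\ 1-\zeta\bar\zeta).$$
This is affine in $\zeta$. So $\partial_\zeta^{q-3}$ annihilates the polynomials of degree $q-4$ in $n$, and it maps (3.6) to a rational function. On the other hand,
$$\partial_\zeta^{q-3}\mathcal G=(q-4)!\int_{\mathbb S^3}v^5\,(\partial_\zeta n\cdot X)^{q-3}\,\delta(n\cdot X).$$
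We restrict this to $\zeta=z$ with $|z|=1$. The plane $n(z)\cdot X=0$ is parametrised by $X_z(\xi)=(\xi_1,\mathcal R_\phi\xi)$, where $\mathcal R_\phi$ is the rotation about the third axis. We conclude that
$$\mathcal I(z)=\int_{\mathbb S^2}(\xi_2-i\xi_3)^{q-3}\,v(X_z(\xi))^5\,d\xi\quad\text{is a rational function of }z.\tag{4.1}$$
The integrand is homogeneous of degree $-3$, so the sphere may be deformed. With $\gamma=(1-\beta^2)^{-1/2}$, one has $X\cdot X=-\xi_2^2-\xi_3^2$ and
$$r_1^2=\xi_3^2+\omega_1B_z,\qquad B_z=\omega_1\xi_1^2+2\gamma\beta\sin\phi\;\xi_1\xi_2+\gamma(1+\beta\cos\phi)\xi_2^2 .$$
In particular $B_{z_0}=2\xi_2(i\xi_1+\gamma\xi_2)$. At $z_0$ the projective line $\xi_3=0$ joins $e_1$ to $\nu$, and these two points are the roots of $B_{z_0}$.

**Step 3.** *A vanishing period.* We continue (4.1) along $\phi=i\vartheta$, $0\le\vartheta<\vartheta_0$. For $\xi\in\mathbb S^2$, the equation $r_j^2=0$ means that
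$$\ell_j\cdot\mathcal R_\phi\xi=\xi_1\pm i\sqrt{(1-|\ell_j|^2)(1-\xi_1^2)}.$$
The right side lies on the ellipse with foci $\pm|\ell_j|$ and semi-major axis $1$. The left side lies in the filled confocal ellipse with semi-major axis $|\ell_j|\cosh\vartheta$. So $r_1$ does not vanish for $\vartheta<\vartheta_0$, and the other $r_j$ do not vanish for $\vartheta\le\vartheta_0$.

For $\vartheta$ close to $\vartheta_0$, deform the sphere by $\xi_2\mapsto\xi_2-ic_0\xi_1$, with $c_0>0$ small and fixed. No $r_j$ vanishes during the deformation. Afterwards $\operatorname{Re}B_z$ is positive definite for $z$ near $z_0$. At the points of the contour where $X\cdot X=0$, we have $r_j=\pm\tau_j$. By continuity the sign is the same for all $j$, so $v=\sum f_j^\pm$ is holomorphic there.

Fix $\delta\ll c_0$. The part $|\xi_3|\ge\delta$ of the integral is holomorphic near $z_0$. We may take the other part to be the cylinder $\mathbb S^1\times[-\delta,\delta]$. On it, $a_1$ and $g=\sum_{j\ne1}f_j$ are holomorphic. Expanding $(f_1+g)^5$ leads to integrals
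$$\int_{-\delta}^\delta\Psi(\xi_3)\,(\xi_3^2+D)^{-N}d\xi_3,\qquad D=\omega_1B_z,$$
with $\Psi$ holomorphic.

For an odd power of $f_1$, $N$ is a half-integer. Expanding the even part of $\Psi$ in powers of $\xi_3^2+D$ shows that the integral is $F_1+F_2\log D$, with $F_1,F_2$ meromorphic in $D$.

For an even power, $N$ is an integer. The integral is then a holomorphic function plus $\pi i$ times the difference of the residues at $\pm i\sqrt D$. This difference is $\sqrt D$ times a meromorphic function.

Since $\mathcal I$ is rational, the terms with a factor $\sqrt{\omega_1}$ add up to zero. We restate this geometrically. Let $C_z$ be the cover of the projective conic $\{r_1^2=0\}$ obtained by adjoining the $r_j$, $j\neq1$, and removing the zeros of these $r_j$ and of $X\cdot X$. Let $\eta_z\in H^1(C_z)$ be the residue along the conic of the projective $2$-form with density
$$(\xi_2-i\xi_3)^{q-3}(5f_1^4g+10f_1^2g^3).$$
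Let $\Gamma_\pm$ be the closed curves $\xi_3=\pm i\sqrt D$ above the deformed circle. We have proved that
$$\int_\Gamma\eta_z\equiv0,\qquad\Gamma=\Gamma_+-\Gamma_-.\tag{4.2}$$

**Step 4.** *The leading term of an arbitrary period.* Outside finitely many values of $z$, the curves $C_z$ form a locally trivial family. Let $\mathcal Z\subset H_1(C_z;\mathbb Q)$ be the space of cycles whose period vanishes identically in $z$. By analytic continuation, $\mathcal Z$ is invariant under monodromy.

For $j\ne1$, let $E_j$ be the compact double cover of the conic defined by $r_j$. It has four branch points, hence genus one. A cycle $\Lambda$ of $C_z$ has an image $\Lambda_j\in H_1(E_j;\mathbb Q)$.

Near $z_0$, set $\xi_3=\sqrt{\omega_1}\,p$. The conic becomes $p^2+B_z=0$, which is still smooth at $z_0$. There it is the double cover $p^2=cs$ of the line $e_1+s\nu$. By Step 1, the zeros of the $r_j$ have distinct limits, which lie above points $s\ne0,\infty$. The two zeros of $X\cdot X$ tend to the point $s=\infty$.

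Any cycle $\Lambda$ is thus the sum of a cycle which stays away from all these limits and from $p=0$, and of small loops around the zeros of $X\cdot X$. These zeros, and the values $r_j=\pm\tau_j$ at them, are rational in $z$. The small loops therefore contribute only integer powers of $\omega_1$.

Let $L$ be as in (2.2) for $f_1$. The residue of $\Psi(\xi_3^2+D)^{-N}$ is
$$c_N\Psi(0)\,\omega_1^{1/2-N}p^{1-2N}+O(\omega_1^{1-N}),\qquad c_N\ne0.$$
We have $N=4L+2$ for $f_1^4g$, and $N=2L+1$ for $f_1^2g^3$. On the line $e_1+s\nu$, the coordinate $\xi_2$ is constant and $a_1=cY_{1L}(\nu)s^L$. Excluding finitely many more directions in Step 1, we may assume $Y_{1L}(\nu)\ne0$. Taking the coefficient of $\omega_1^{-4L-3/2}$, we obtain
$$\sum_{j\ne1}\int_{\Lambda_j}f_j(e_1+s\nu)\,s^{-3/2}ds=0\qquad\text{for all }\Lambda\in\mathcal Z.\tag{4.3}$$
As in Lemma 4.2 these forms have no residues, so each integral depends only on $\Lambda_j$.

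**Step 5.** *Isolating one pair.* We first check that $\Gamma_2\neq0$. Both $B_{z_0}$ and $r_2^2$ have a continuous square root on the deformed circle $\mathbb S^1$. The image of this circle in the projective line therefore separates the two roots of $B_{z_0}$, and also those of $r_2^2$. It encloses exactly two of the four branch points of $\mathsf y^2=B_{z_0}r_2^2$. The holomorphic form of this curve thus has a nonzero period on $\Gamma_+$, and it has the opposite period on $\Gamma_-$. This proves that $\Gamma_2\ne0$.

Next we locate the degenerations of $E_j$. In the rest frame of $e_1$, write $n=\omega_1(1,\theta)$. The conic consists of the points $(1,\theta+i\sigma)$ with $\sigma\perp\theta$ and $\sigma^2=1$. Set $\varkappa=\omega_j/\omega_1$. On the conic,
$$r_j^2=\tau_j^2-1,\qquad\tau_j=\varkappa-i\,b\cdot\sigma,\qquad b^2=2\gamma_j\varkappa-\varkappa^2-1,$$
where $b$ is the component of $y_1(e_j)$ orthogonal to $\theta$. The two roots of $\tau_j=\pm1$ merge when $(\varkappa\mp1)^2+b^2=0$, that is, when $\varkappa=0$. Roots with opposite signs merge only when $b^2=0$.

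By Step 1, $E_j$ is smooth at $z_2$ for $j\neq1,2$. The branch points of $E_2$ merge there in two separate pairs, so its modular invariant has a pole. The monodromy $T$ around $z_2$ is thus trivial on $H_1(E_j)$ for $j\ne2$, and nontrivial on $H_1(E_2)$. Since the modular invariant is not constant, the monodromy group of $E_2$ has finite index in $SL_2(\mathbb Z)$. In particular it acts irreducibly.

By (4.2) and irreducibility, $\mathcal Z$ maps onto $H_1(E_2;\mathbb Q)$. Let $\mathcal Z'$ be the invariant subspace of the $\Lambda\in\mathcal Z$ with $\Lambda_j=0$ for all $j\ne2$. It contains $(T-1)\mathcal Z$. Its image in $H_1(E_2;\mathbb Q)$ is therefore nonzero, and so it is the whole space. By (4.3), all the periods of $f_2(e_1+s\nu)s^{-3/2}ds$ vanish. This contradicts Lemma 4.2. ∎

## 5. Far fields with one velocity

**Proposition 5.1.** *Let $v\ne0$ be a multipole field whose only component is $f_1$, and let $v'=\sum f_j'$ be any multipole field. If $\mathcal G[v^4v']$ is elementary, then $f'_j=0$ for all $j\ne1$.*

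We work in the rest frame of $e_1$. Then $v=|x|^{-k}Y(x/|x|)$, where $Y$ is harmonic of degree $k-1$. We set $D=4k-4$.

### 5.1. Sequences of Legendre type

Let $\mathsf P_l$ and $\mathsf Q_l$ be the Legendre functions, and let $\mathsf R_l$ denote a general solution of Legendre's equation. We refer to [Ol] for their standard properties.

For $c>1$, let $\mathcal V_c$ be the space of expressions $a(l)\mathsf R_l(c)+b(l)\mathsf R_l'(c)$ with $a,b$ rational. The shift $l\mapsto l+1$ acts on it through
$$\mathsf R_{l+1}=c\,\mathsf R_l+\frac{c^2-1}{l+1}\mathsf R_l',\qquad\mathsf R'_{l+1}=(l+1)\mathsf R_l+c\,\mathsf R_l'.\tag{5.1}$$
This transformation is regular and invertible for $l>-1$.

An element of $\mathcal V_c$ is *even*, or *odd*, if $a$ and $b$ are so under $l\mapsto-1-l$. This involution exchanges the shift and its inverse. By Legendre's equation, the derivatives $\mathsf R_l^{(i)}(c)$ are even. So are the primitives
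$$\mathsf R_l^{(-i)}=\frac{(c^2-1)^i\,\mathsf R_l^{(i)}}{\Pi_i(l)},\qquad\Pi_i(l)=\prod_{a=0}^{i-1}(l-a)(l+1+a).$$

Fix $j\ne1$, and let $c=c_j=1/|\ell_j|$. On $\mathbb S^2$, let $\mu$ be the coordinate along $\ell_j$, and $\theta_\pm$ the conjugate complex coordinates orthogonal to it. Then $\omega_j$ is a multiple of $c-\mu$. We call $a_l$ the *coefficient* of the function $\sum_l(2l+1)a_l\,\theta_\pm^m\mathsf P_l^{(m)}(\mu)$.

Differentiate or integrate Heine's formula $(c-\mu)^{-1}=\sum(2l+1)\mathsf Q_l(c)\mathsf P_l(\mu)$. For $i\in\mathbb Z$ and large $l$, this shows that
$$\theta_\pm^m(c-\mu)^{-m-1-i}\quad\text{has coefficient}\quad\text{const}\cdot\mathsf Q_l^{(i)}(c),\tag{5.2}$$
where a factor $\log(c-\mu)$ is to be inserted when the exponent is nonnegative.

On the mode $\theta_+^m$, multiplication by $\mu$ and by $\theta_+$ acts on the coefficients by
$$a_l\mapsto\frac{(l-m)a_{l-1}+(l+m+1)a_{l+1}}{2l+1},\qquad a_l\mapsto\frac{a_{l-1}-a_{l+1}}{2l+1}.\tag{5.3}$$
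Both operations preserve parity. Multiplication by $\theta_-$ also has rational coefficients.

**Lemma 5.2.** *Consider a finite sum, over $j\ne1$ and over the modes, of expansions whose coefficients belong to $\mathcal V_{c_j}$ and are evaluated at $\mathsf R=\mathsf Q$. If its component of degree $l$ vanishes for all large $l$, then each coefficient is zero in $\mathcal V_{c_j}$.*

*Proof.* Write $c=\cosh\xi$. The sequence $e^{l\xi}l^{1/2}\mathsf Q_l(c)$ has a complete expansion in powers of $1/l$, with nonzero leading term. We claim that a nonzero element of $\mathcal V_c$ gives a sequence equivalent to $Cl^ae^{-l\xi}$, with $C\neq0$.

If not, $\mathsf Q_{l+1}/\mathsf Q_l$ agrees to all orders with a rational function $y$. Then
$$(l+1)y(l)+\frac l{y(l-1)}=(2l+1)c,\qquad y(l)=e^{-\xi}\Big(1-\frac1{2l}+\cdots\Big).$$
By the first relation, the non-integer zeros and poles of $y$ come in pairs at distance $1$. The sum of the zeros minus the sum of the poles is thus an integer. By the second relation it equals $1/2$. This proves the claim.

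Now evaluate the sum at a generic point of $\mathbb S^2$, whose angles $\vartheta_j\in(0,\pi)$ with the $\ell_j$ are distinct. Suppose that some coefficient of index $j$ is nonzero. By the claim and Laplace's asymptotic formula for $\mathsf P_l^{(m)}$, this index contributes
$$l^{a_j}e^{-l\xi_j}\big(C_je^{il\vartheta_j}+C_j'e^{-il\vartheta_j}+o(1)\big),\qquad C_j\neq0.$$
The largest of these contributions cannot cancel, since their frequencies are distinct. ∎

### 5.2. Proof of Proposition 5.1

**Step 1.** *Spherical harmonics.* In the region $|t|\le|x|$, set $\sigma=t/|x|$. There $v'$ is a homogeneous free wave, which is bounded up to $\sigma=\pm1$. Separation of variables shows that, for large $l$, its component of degree $l$ is $|x|^{-k'}\mathsf P_l^{(k'-1)}(\sigma)\,s_l(x/|x|)$. Setting $\sigma=1$ gives
$$s_l=\frac{\text{const}}{\Pi_{k'-1}(l)}\sum_{j\ne1}\pi_l\big(f_j'^+(1,\theta)\big),\tag{5.4}$$
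where $\pi_l$ is the projection on spherical harmonics of degree $l$.

For $l>q-4$, the polynomial terms and the region $|t|>|x|$ do not contribute to $\pi_l\mathcal G$. By the Funk–Hecke formula and $k'-1$ integrations by parts,
$$\pi_l\mathcal G=\text{const}\sum_{l'}I(l,l')\,\pi_l(Y^4s_{l'}),\qquad I(l,l')=\int_{-1}^1\mathsf P_l^{(-N)}\mathsf P_{l'}\,d\sigma,\qquad N=D+2.\tag{5.5}$$
Here $l-l'$ is even and $|l-l'|\le D$. Iterating $(2l+1)\mathsf P_l^{(-1)}=\mathsf P_{l+1}-\mathsf P_{l-1}$, we find for $l'=l+N-2i$ that
$$I(l,l')=2(-1)^i\binom Ni\prod_{a=0}^N\frac1{l+l'+1-N+2a}.\tag{5.6}$$
Since $N$ is even, $I$ is odd under $(l,l')\mapsto(-1-l,-1-l')$.

**Step 2.** *The highest mode.* Suppose that $f'_j\ne0$ for some $j\ne1$. Let $m\ge0$ be its highest mode about the axis $\ell_j$.

On the light cone, $f_j'^+$ is a combination, with nonzero coefficients, of the functions $Y_{jl}(y_j(n))\,\omega_j^{-k'-l}$, $l<k'$. Its mode $m$ is thus a combination of the functions $\theta_+^m(c-\mu)^{-a}$ with $k'+m\le a\le2k'-1$. By (5.2) and (5.4), the corresponding coefficient of $s_l$ is the nonzero even element
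$$\mathsf e(l)=\frac1{\Pi_{k'-1}(l)}\sum_{i=k'-1}^{2k'-2-m}c_i\mathsf R_l^{(i)}(c)=\frac{a\,\mathsf R_l^{(m)}(c)+b\,\mathsf R_l^{(m+1)}(c)}{\Pi_{k'-1}(l)}.\tag{5.7}$$
By Legendre's equation, $a$ and $b$ are polynomials in $l(l+1)$, of degrees at most $k'-1-m$ and $k'-2-m$ respectively. The two functionals in the numerator are independent when $l\ge m$ is an integer, and when $l$ is a half-integer.

The highest mode of $Y^4$ is $\theta_+^MB(\mu)$, where $B$ has degree exactly $D-M$. Let $K(l,l')$ be the matrix of multiplication by this function. We compute it from (5.3), multiplying by $B$ first. It is regular for $l-D\ge0$. Moreover $K(l,l-D)\ne0$ if $l-D$ is an integer $\ge m$, or if $l-D=1/2$.

The coefficient of index $j$ and mode $M+m$ in (5.5) is odd. That of an elementary function is even, by (5.2). By Lemma 5.2 they are equal, so both vanish:
$$\sum_{|l-l'|\le D}I(l,l')K(l,l')\,\mathsf e(l')=0\quad\text{in }\mathcal V_c.\tag{5.8}$$

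**Step 3.** *The extreme pole.* Assume first that $\mathsf e$ has a pole at an integer $\ge m$, and let $d$ be the largest one. At $l=d+D$, the factors $I$ are finite and nonzero. In view of (5.1), the term $l'=l-D$ of (5.8) has a pole there and the other terms do not. This is impossible.

Otherwise $a$ and $b$ vanish at $l=m,\dots,k'-2$. The bounds on their degrees then give $\mathsf e=C\,\mathsf R_l^{(m)}(c)/\Pi_m(l)$ with $C\neq0$. So $\mathsf e$ is regular and nonzero at half-integers. At $l=D+1/2$, the factor $I(l,l')$ has a pole only for $l'=l-D$, by (5.6). Again exactly one term of (5.8) is singular, which is impossible. ∎

## 6. Unique continuation from infinity

**Proposition 6.1.** *If $w=\partial_eu$ is flat, then $w=0$ for all large $t$.*

*Proof.* **Step 1.** *Decay near past null infinity.* By Corollary 2.4, $\partial^\alpha u(0,x)\lesssim_*|x|^{-1-|\alpha|}$. In $\{t\le0,\ R\ge2A\}$, the solution $u$ thus coincides with a small global solution, all of whose derivatives by rotations and translations have finite energy. By Strichartz estimates and the Sobolev embedding, all the angular derivatives of $w$ are bounded there.

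Let $U=|x|-t\approx|X|$ and $z=|x|w$. Then
$$-4\partial_U\partial_Rz=|x|^{-2}\Delta_{\mathbb S^2}z+5u^4z.$$
Assume that $z\lesssim_*U^{-n}R^{-N}$ for all $N$. This holds for $n=0$, since $w$ is flat. By interpolation, $\Delta_{\mathbb S^2}z$ obeys the same bounds.

Hence $\partial_Rz$ has a limit as $U\to\infty$. This limit is zero, because $E_-(A)=0$ implies that $z\to0$ in $L^2(dR\,d\theta)$. So $\partial_Rz\lesssim_*U^{-n-1}R^{-N}$. Integrating in $R$ from $t=0$, we obtain the assumption for $n+1$.

Fix a large $t_0$. We have shown that $w$ decays faster than any power of $|X|$ in $\mathcal D=\{|x|>|t-t_0|\}$. By interpolation, so do its derivatives.

**Step 2.** *A Carleman estimate.* In $\mathcal D$, write $X=(t_0,0)+e^s\xi$ with $\xi\cdot\xi=-1$, and set $W=e^sw$. Then
$$W''+\mathcal AW=-5e^{2s}u^4W,\qquad e^{2s}u^4\lesssim e^{-|s|},$$
where $\mathcal A$ does not depend on $s$ and is symmetric on $L^2(\{\xi\cdot\xi=-1\})$. In this space, $W$ and its derivatives are bounded as $s\to-\infty$, and decay faster than any exponential as $s\to+\infty$.

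Let $\phi'=\Lambda(2+\tanh(s/2))$ and $Z=e^\phi W$. Expanding the square into its symmetric and antisymmetric parts, we get
$$\int\|e^\phi(W''+\mathcal AW)\|^2ds\ \ge\int\Big(4\phi''\|Z'\|^2+(4\phi'^2\phi''-\phi'''')\|Z\|^2\Big)ds\ \gtrsim\ \Lambda^3\!\int e^{-|s|}\|Z\|^2ds$$
for large $\Lambda$. The left side is at most $C\int e^{-2|s|}\|Z\|^2ds$. Hence $w=0$ in $\mathcal D$. The Cauchy data of $w$ vanish at time $t_0$, so $w=0$ for $t\ge t_0$. ∎

## 7. Proofs of the theorems

### 7.1. Proof of Theorem 1.3

If $u$ has a leading field with at least two nonzero components, then (ii) holds by Propositions 3.4 and 4.1. Otherwise $u$ is flat, or its leading field has a single component, which we call $f_1$. We claim that $w=\partial_{e_1}u$ is then flat.

If $u$ is flat, this follows from Corollary 2.4. In the other case, suppose that $w$ has a leading field $v'$, of order $k'$. By Propositions 3.4 and 5.1, $v'$ has only a component of index $1$, so it does not depend on $\tau_1$.

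Choose $y\perp e_1$ with $|y|=S^\delta$ and $|v'(y)|\approx S^{-\delta k'}$, where $0<\delta<1/k'$ and $S$ is large. Integrate $w=v'+O_*(|y|^{-k'-1})$ for $S\le\tau_1\le2S$. We get
$$|u(2Se_1+y)-u(Se_1+y)|\gtrsim S^{1-\delta k'},$$
which contradicts Proposition 2.1. This proves the claim.

By Proposition 6.1, $u$ is a travelling wave with velocity $\ell_1$. Then (1.2) forces $J=1$. ∎

### 7.2. Proof of Theorem 1.2

Suppose that $E_-(A)=0$. Then we are in case (ii) of Theorem 1.3. In particular $k\ge3$, and $\partial^\alpha u\lesssim_*r^{-k-|\alpha|}$ for $t\ge0$.

Consider the moments (3.2) with $H=u^5$ and $L=k$. By (3.5) and Step 2 of Subsection 3.2,
$$M_{jl}=4\pi(-1)^l\tau^{l+1-k}Y_{jl}+O_w(\tau^{(l-k)+}).\tag{7.1}$$
Consequently, $f_j$ is simple as soon as
$$\mu_{j\alpha}'=O_w(\tau^{1-k-\delta})\quad\text{for all }|\alpha|<k\text{ and some }\delta>0.\tag{7.2}$$

**Case (b).** Here $|u|\lesssim1/r$. By dominated convergence, for $|\alpha|\le1$ the moment $\mu_{j\alpha}$ converges in the mean to $\int Q_j^5y^\alpha dy$. Since $k\geq 3$, (7.1) shows that these limits are zero. They are the monopole and dipole coefficients of $Q_j$. So $\kappa(Q_j)\ge3$ for all $j$, a contradiction.

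**Case (c).** We may assume $\kappa\ge3$. Compare the $L^6$ norms of $u$ and of the $j$-th soliton on the annulus $r_j\approx t^\delta$, with $\delta$ small. Since $u\lesssim_*r^{-k}$ and $d(t)=O(t^{-\alpha})$, we get $k\le\kappa(Q_j)$ for every $j$.

On the support of $\chi_j$ we then have
$$u^5-Q_j(y_j)^5\lesssim_*r^{-4k}|u-Q_j(y_j)|,\qquad\|u-Q_j(y_j)\|_{L^6_x}\lesssim t^{-\alpha}+t^{1/2-k}.$$
By Hölder's inequality, each moment is a constant plus $O_w(\tau^{-\alpha+})+O_w(\tau^{(1/2-k)+})$. Since $\alpha>k-2$, (7.2) holds for all $j$, a contradiction.

**Case (a).** At least two components are nonzero. We can thus fix $j$ such that $f_j\ne0$ and the elements of $\mathcal K_j$ are nondegenerate. In the rest frame $(\tau,y)$ of $e_j$, the function $\tilde u=\chi_ju$ satisfies
$$\Box\tilde u-\tilde u^5=O_*(\tau^{-k-2})\mathbf 1_{|y|\approx\tau}.\tag{7.3}$$

**Step 1.** *Modulation.* Rescale (1.2) at the point where the center of the soliton crosses the slice $\{\tau=\text{const}\}$. On bounded sets, we use the continuity of the flow. Outside a large ball, we use the small data theory. This shows that $\vec{\tilde u}(\tau)$ is $o(1)$-close in $\mathcal H$ to $(Q,0)$, where $Q$ is a translate of an element of $\mathcal K_j$ rescaled by a factor $\lambda\lesssim_*1$.

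By nondegeneracy, $\Sigma$ is a smooth manifold near such a $Q$, with tangent space $\ker L_Q$ (see [DKM2]). We decompose $\tilde u=Q(\tau)+g$, where $g$ is orthogonal to $\ker L_Q$ in $\dot H^1$. Set
$$\mathcal N^2=\|g\|_{\dot H^1}^2+\|\tilde u_\tau\|_{L^2}^2.$$
Differentiating the orthogonality conditions gives $\|Q_\tau\|_{\dot H^1}\lesssim\mathcal N/\lambda$. All constants are uniform, by scaling and the compactness of $\mathcal K_j$.

The energy of $Q(\tau)$ is constant. By (7.3), the energy of $\tilde u$ differs from it by $O_*(\tau^{1-2k})$. Let $P$ be the projection on the negative eigenspaces of $L_Q$. The coercivity of $L_Q$ modulo its kernel and these eigenspaces yields
$$\mathcal N^2\lesssim-\langle L_QPg,Pg\rangle+O_*(\tau^{1-2k}).\tag{7.4}$$

**Step 2.** *Control of the unstable modes.* Let $\mathcal Y=\langle Pg,\tilde u_\tau\rangle$, so that $|\mathcal Y|\lesssim\lambda\mathcal N^2$. Since $PQ_\tau=0$, (7.3) and (7.4) give
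$$\mathcal Y'=\|P\tilde u_\tau\|_{L^2}^2-\langle L_QPg,Pg\rangle+O(\mathcal N^3)+O_*(\tau^{1/2-k}\mathcal N)\ \ge\ c\,\mathcal N^2-O_*(\tau^{1-2k}).$$
In particular $\mathcal Y'\ge c\tau^{-\varepsilon}|\mathcal Y|-O_*(\tau^{1-2k})$. Since $\mathcal Y$ grows at most polynomially, it follows that $\mathcal Y\lesssim_*\tau^{1-2k}$. Integrating, we obtain
$$\frac1S\int_S^{2S}\mathcal N^2d\tau\lesssim S^{(1-2k)+}.$$
Finally $\mu'_{j\alpha}\lesssim_*\mathcal N+\tau^{-k}$, by the Cauchy–Schwarz inequality. Thus (7.2) holds for any $\delta<1/2$, and $f_j$ is simple. This contradiction ends the proof. ∎

## Appendix A. Proof of Proposition 2.1

**Step 1.** *Local smallness.* Fix a small $\eta>0$, then $A$ large, then a small $\varepsilon>0$. In the unmodulated case we may take $\varepsilon=0$. Call *core* the set $\{r\le C_\varepsilon|X|^\varepsilon\}$. Set $\sigma=c_\varepsilon|X|^{-\varepsilon}$ in the core and $\sigma=cr$ outside it.

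By (1.2), (1.3) and finite speed of propagation, $u$ coincides on each set $B(X,10\sigma(X))\cap\Omega$ with a global solution of norm at most $\eta$. By the energy inequality, the trace of such a solution on a light cone is $O(\eta)$ in $\dot H^1(\mathbb R^3)$. The Sobolev, Hardy and trace inequalities then give
$$\|u\|_{L^6(\text{cone})}\lesssim\eta,\qquad\int_{\text{cone}}\frac{u^4}{|z|}\,dz\lesssim\eta^4,\qquad\int_{\text{sphere}}u^4\lesssim\eta^4.\tag{A.1}$$
The Picard iterates of this solution satisfy the same bounds.

**Step 2.** *The bound on $u$.* Cover the future cone of $X$ by such balls. Outside the core, $O(1)$ balls of each dyadic radius $2^i$ suffice. By (A.1), each contributes $O(\eta^52^{i/2}/\max(2^i,r(X)))$ to the part $|z|\ge\sigma(X)$ of $G_+(|u|^5)(X)$, if $X$ is not in the core. In the core, $O(|X|^{C\varepsilon})$ balls suffice. In all cases this part is bounded by a multiple of
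$$B(X)=\eta^5r^{-1/2}+C_\varepsilon|X|^{C\varepsilon}r^{-1}.$$
The remaining part is locally integrable. The energy of $u$ in $\{|x|\ge t-C\}$ tends to $0$ as $t\to+\infty$. The argument of Lemma 2.2 thus shows that $u-G_+(u^5)$ is constant. Averaging over large distant balls, we see that this constant is zero.

Fix $X_0$, and let $\sigma=\sigma(X_0)$ and $t_1=t(X_0)+\sigma$. Consider the solid future cone with vertex $X_0-(\sigma,0)$, truncated at time $t_1$. On its intersection with $\Omega$,
$$u=h+G_+(u^5\mathbf 1_{t<t_1}),\qquad|h|\lesssim B(X_0)\,g,\qquad g=\Big(\frac\sigma{t_1-t}\Big)^{1/2},$$
where $h=G_+(u^5\mathbf 1_{t>t_1})$ is the free wave with the data of $u$ at time $t_1$.

Let $u_n$ be the Picard iterates. We use the second bound of (A.1) for $|z|<(t_1-t)/2$, and the third for larger $|z|$. This gives $G_+(u_n^4g\mathbf 1_{t<t_1})\lesssim\eta^4g$. By induction $|u_n|\lesssim B(X_0)g$, and therefore $|u|\lesssim B$.

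It follows that
$$|u|\le C\eta^4G_+(r^{-2}|u|)+C_\varepsilon|X|^{C\varepsilon}r^{-1}.$$
We iterate this inequality, using (2.1) with $a=1/2$ and $a=3/4$. We get $|u|\lesssim|X|^{C\varepsilon}r^{-3/4}$. A last application of (2.1) to $u=G_+(u^5)$ gives $|u|\lesssim|X|^{C\varepsilon}/r$.

**Step 3.** *Derivatives.* Assume that the bound holds for the derivatives of order at most $|\alpha|$. Let $w$ be a difference quotient of $\partial^\alpha u$, with a small future timelike increment. Then $w=G_+(Vw)+O_*(1/r)$, with $V\lesssim_*r^{-4}$.

Fix a small $\delta>0$ and a large $K$. Let $\mu=K+|X|$ and $N=\sup_\Omega\mu^{-\delta}|w|$, which is finite. For $1\le D\le\mu$, let $G^D$ be $G_+$ smoothly truncated to $|z|\le D$. Since $r^{-4}$ is integrable on light cones, uniformly,
$$w=G^D(Vw)+O\big(\mu^\varepsilon(1+N\mu^\delta/D)\big).\tag{A.2}$$
Up to the same error, $w$ is a difference quotient of $G^D\partial^\alpha(u^5)$. The operator $G^D$ maps $L^2$ to $H^1$, with norm at most a power of $D$. Using this with $D^5$ in place of $D$, we get
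$$\|w\|_{L^1(B(X,4D)\cap\Omega)}\lesssim\mu^\varepsilon\big(D^C+N\mu^\delta/D\big).$$

Now insert (A.2) into itself. The kernel of $G_+G_+$ is bounded, since it is a constant multiple of the indicator function of the solid cone. So $|w(X)|$ satisfies the same estimate.

Taking $D=\mu^{\delta/2C}$ and $\varepsilon$ small, we obtain $N\lesssim1+K^{-c}N$. Thus $N$ is bounded independently of the increment, and $\nabla_{t,x}\partial^\alpha u\lesssim_*1$. Finally, (2.1) improves this to $\nabla_{t,x}\partial^\alpha u\lesssim_*1/r$. ∎
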